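\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\MT}{\mathbf{MT}\theta}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\title{The space of nodal curves in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a stable range the Severi variety of irreducible nodal plane curves of degree $d$ and genus $g$ has the integral homology of an explicit space of sections over $\bC\bP^2$. This holds when $g$ and $d-g$ are large, and also when the number of nodes is large but at most a fixed multiple of $d^2$. The stable rational Betti numbers are the same in the two cases, and they grow exponentially.
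\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $P=\bC\bP^2$. Fix a degree $d$ and a genus $g$, and put $\delta=\binom{d-1}{2}-g$. The \emph{Severi variety}
$$V_{d,g}\subset \bP H^0(P,\cO(d))$$
consists of the irreducible curves having exactly $\delta$ nodes and no other singularities. Equivalently, it is the space of unparametrised holomorphic immersions of degree $d$ of genus $g$ curves in $P$ whose only self-intersections are transverse double points. It is smooth of dimension $3d+g-1$.

Its connectedness was the Severi problem, solved by Harris \cite{Harris}. Diaz and Harris \cite{DH} studied its divisor classes and conjectured that its Picard group is torsion, which Edidin \cite{Edidin} proved when there are sufficiently many nodes. We are concerned with its homology in arbitrary degrees.

For the space of all smoothly immersed surfaces in a simply-connected manifold, Randal-Williams \cite{RW} identified the stable homology using the infinite loop spaces of Madsen and Weiss \cite{MW, GMTW}. Cantero and Randal-Williams \cite{CRW} treated embedded surfaces in dimensions at least five, where the answer is a space of sections. A nodal curve lies between these cases: it has double points, but is forbidden triple points and tangencies. The model for its homology records this as follows.

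For a two-dimensional complex vector space $T$, let $X(T)$ be the space of those subsets of $T$ which are empty, an affine complex line, or a union of two non-parallel such lines. It is topologised so that lines can disappear at infinity. These spaces form a bundle $X(TP)\to P$. The path components of its space of sections are indexed by two integers, a degree and a number of nodes, and we denote them by $\Gamma_{d,\delta}$. Magnifying a nodal curve at each point of $P$ defines a \emph{scanning map}
$$\mathscr{S}: V_{d,g}\lra \Gamma_{d,\delta},$$
which we construct in Section \ref{sec:scan}.

\begin{MainThm}\label{thm:A}
The map $\mathscr{S}$ induces an isomorphism on integral homology
\begin{enumerate}[(i)]
\item in degrees $*\leq \min\left(\tfrac{2g}{3},\tfrac{d-g}{30}\right)-2$;
\item in degrees $*\leq \min\left(\tfrac{\delta}{2},\tfrac{d}{40}\right)-2$, provided that $\delta\leq \tfrac{d^2}{400}$.
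\end{enumerate}
\end{MainThm}

For a given degree, the two parts concern opposite ends of the range of possible genera. Part (i) rests on stability for moduli spaces of surfaces, and part (ii) on stability for configuration spaces of nodes, yet they have the same answer. We expect $\mathscr{S}$ to be a homology isomorphism in a range tending to infinity with $\min(g,\delta)$, but we do not prove this for the intermediate genera. The numerical constants have not been optimised.

The rational cohomology of $\Gamma_{d,\delta}$ is computed by a differential graded algebra which we describe in Section \ref{sec:calc}. It has the following consequence.

\begin{MainThm}\label{thm:B}
There are integers $\beta_k$ and $\delta_k$ such that
$$\dim H^k(V_{d,g};\bQ)=\beta_k$$
whenever $k$ lies in either range of Theorem \ref{thm:A} and $\delta\geq\delta_k$. They satisfy $\beta_1=\beta_2=0$, $\beta_3=2$, and
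$$\limsup_{k\to\infty}\beta_k^{1/k}\geq 2^{1/4}.$$
\end{MainThm}

The vanishing of $\beta_2$ agrees with the conjecture of Diaz and Harris, but it is not representative of higher degrees. For comparison, the stable rational cohomology of the space of smooth plane curves is just that of $PGL_3(\bC)$, by a theorem of Tommasi \cite{Tommasi}.

\subsection{Relation to other work}

Scanning for smooth hypersurfaces is due to Aumonier \cite{Au1, Au2}; see also \cite{AC}. Cela, Urundolil Kumaran and Yan \cite{CUY} apply his $h$-principle to the open set of all nodal curves, with the number of nodes left free. Ayala \cite{Ayala} and Aumonier \cite{Au4} treat the moduli of all maps from curves to projective space. None of these results controls the self-intersections of a curve of given genus.

Our comparison principle, Proposition \ref{prop:compare}, is a form of Vassiliev's resolution of a discriminant \cite{Vassiliev}, and resembles the uniqueness theorem for analytic functors of Goodwillie and Weiss \cite{GW}. The description of immersions by labelled configurations is due to Koschorke and Sanderson \cite{KS}, and $X(T)$ is a classifying space for multisingularities in the manner of \cite{RS, Kazarian}. The use of stability to split off marked points goes back to B\"odigheimer and Tillmann \cite{BT}.

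\subsection{Outline}

In Section \ref{sec:compare} we show that two complements of discriminants can be compared by looking at finitely many points at a time. Section \ref{sec:scan} constructs the scanning maps. In Section \ref{sec:large} we apply the comparison twice, first over the curve and then over the plane, to prove Theorem \ref{thm:A} (i). Section \ref{sec:few} proves Theorem \ref{thm:A} (ii), and Section \ref{sec:calc} proves Theorem \ref{thm:B}.

\section{Comparing complements of discriminants}\label{sec:compare}

We call a map \emph{homologically $k$-connected} if it induces an isomorphism on integral homology in degrees below $k$ and a surjection in degree $k$. Dimensions and codimensions are real in this section.

\subsection{Homology with coefficients in a sheaf}

For a presheaf $\sF$ of abelian groups on a space $B$, set
$$C_n(B;\sF):=\bigoplus_{\sigma:\Delta^n\to B}\ \colim_{U\supset\sigma(\Delta^n)}\sF(U),$$
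with the usual boundary map. This functor of $\sF$ is exact and preserves colimits. If the stalks of $\sF$ vanish, then every chain is annihilated by iterated barycentric subdivision, so the complex is acyclic. The homology $H_*(B;\sF)$ therefore depends only on the sheafification of $\sF$. It has the following properties, where $\bZ_W$ is the constant sheaf on $W$ extended by zero.
\begin{enumerate}
\item[(H1)] It commutes with filtered colimits, and takes short exact sequences of sheaves to long exact sequences.
\item[(H2)] If $U'\subset U$ are open and $W=U\setminus U'$, then $H_*(B;\bZ_W)=H_*(U,U')$.
\item[(H3)] If $\pi:\tilde B\to B$ is a local homeomorphism, then $H_*(\tilde B;\sF)\cong H_*(B;\pi_!\sF)$.
\end{enumerate}
For (H3), resolve $\sF$ by sums of sheaves $\bZ_U$ with $\pi|_U$ injective, and apply (H2).

Say that $Y\subset B$ has \emph{codimension at least $c$} if, for each map $u$ to $B$ from a compact polyhedron of dimension less than $c$, every neighbourhood of $u$ contains a path from $u$ to a map missing $Y$.
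\begin{enumerate}
\item[(H4)] If the stalks of a sheaf $\sF$ vanish outside such a set $Y$, then $H_j(B;\sF)=0$ for $j<c$.
\end{enumerate}
Indeed, a $j$-cycle is carried by a map from a $j$-dimensional polyhedron. Its coefficients, and the relations making it a cycle, are defined on neighbourhoods of the simplices. It can therefore be transported along a small homotopy, and it becomes zero once it misses $Y$.

A map $\varphi:A\to B$ gives a chain map $C_*(A;\varphi^{-1}\sF)\to C_*(B;\sF)$, where we use the presheaf inverse image. Write $h_*(\sF)$ for the homology of its cone, and $h_*(W):=h_*(\bZ_W)$. We use the same notation on a space $\tilde B$ as in (H3), with respect to $A\times_B\tilde B\to\tilde B$.

\subsection{The comparison principle}

Let $M$ be a closed smooth $n$-manifold and $Z\subset B\times M$ be closed. We call the fibre $Z(b)\subset M$ the set of \emph{bad points} of $b$. For a finite set $S\subset M$, put
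$$Z_S:=\{b \mid S\subset Z(b)\},\qquad B^\circ:=\{b\mid Z(b)=\emptyset\},\qquad A^\circ:=\varphi^{-1}(B^\circ).$$

\begin{prop}\label{prop:compare}
Suppose that
\begin{enumerate}[(i)]
\item $h_j(Z_S)=0$ for $j\leq k+(n+1)|S|$, whenever $0\leq |S|\leq k$;
\item in both $A$ and $B$, the locus with more than $k$ bad points has codimension at least $2k+2$, and the locus with infinitely many has codimension at least $(n+2)k+2$.
\end{enumerate}
Then $A^\circ\to B^\circ$ is homologically $k$-connected.
\end{prop}

\begin{proof}
Let $\sC_s(U)$ be the group of locally constant integer-valued functions on
$$\{(b,y_1,\ldots,y_s)\mid b\in U,\ y_i\in Z(b)\}$$
which are alternating in the $y_i$. As $M$ is compact, the stalk of the sheaf $\sC_s$ at $b$ consists of such functions on $Z(b)^s$. The \v{C}ech differential gives a sequence
$$0\lra\bZ_{B^\circ}\lra \sC_0\lra\sC_1\lra\cdots.$$
It is exact: if $Z(b)\neq\emptyset$, then inserting a chosen bad point contracts the stalk at $b$. Let $\sR_s$ be the kernel of $\sC_s\to\sC_{s+1}$, so that $\sR_0=\bZ_{B^\circ}$ and $\sC_s/\sR_s=\sR_{s+1}$. By (ii) and (H4), $h_j(\sR_{k+1})=0$ for $j\leq 2k+1$. By the long exact sequences it is now enough to prove that
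\begin{equation}\label{eq:Cs}
h_j(\sC_s)=0\quad\text{for } j\leq k+s,\ s\leq k.
\end{equation}

Fix $s\leq k$ and put $m=k+(n+1)s$. For a closed subset $K\subset\mathrm{Sym}^s(M)$, define $\sC^K$ in the same way as $\sC_s$, using only the tuples which lie over $K$. Triangulate $\mathrm{Sym}^s(M)$. We claim that if $K$ is a subcomplex, of dimension at most $e$, of an iterated barycentric subdivision, then $h_j(\sC^K)=0$ for $j\leq m-e$. Taking $e=ns$ gives \eqref{eq:Cs}.

If $K$ is any single point, then $\sC^K$ is either zero or $\bZ_{Z_S}$ with $|S|=s$, so (i) applies. This deals with $e=0$, and we proceed by induction on $e$. The sequence
$$0\lra\sC^{K'\cup K''}\lra\sC^{K'}\oplus\sC^{K''}\lra\sC^{K'\cap K''}$$
is exact, and its last map is onto at each $b$ with $Z(b)$ finite. By (ii) and (H4), the cokernel has $h_j=0$ for $j\leq m+1$. So if $\dim(K'\cap K'')<e$ and $j\leq m-e$, the inductive hypothesis shows that
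$$h_j(\sC^{K'\cup K''})\lra h_j(\sC^{K'})\oplus h_j(\sC^{K''})$$
is injective. A non-zero class in $h_j(\sC^K)$ therefore remains non-zero on some simplex of $K$. Subdividing repeatedly, it remains non-zero on a nested sequence of simplices $K_i$ whose intersection is a point $x$. But $\colim\sC^{K_i}=\sC^{\{x\}}$, as one sees on stalks, and this contradicts (H1).
\end{proof}

\section{Spaces of lines and scanning maps}\label{sec:scan}

\subsection{The space $X(T)$}\label{sec:X}

Let $T$ be a Hermitian plane and $\Aff(T)$ be its space of affine complex lines. The one-point compactification $Y(T)\cong\bC\bP^2$ of $\Aff(T)$ is the Thom space of $T/\ell\to\bP(T)$, where $\ell$ is the tautological bundle.

Let $\hat X(T)$ be the space of non-zero polynomials on $T$ which either have degree at most one, or have the form $q(\,\cdot-x)$ with $x\in T$ and $q$ a non-degenerate quadratic form. We topologise $X(T)$ as $\hat X(T)/\bC^\times$. It contains $Y(T)$. It also contains the closed subspace $N\simeq\bR\bP^2$ of pairs of lines through the origin, which has $T\times N$ as an open neighbourhood.

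We shall often use the following homotopy, which we call \emph{zooming}. Move each line parallel to itself and away from the origin, keeping the lines through the origin fixed, until all lines at distance at least $\eta$ have reached infinity. For small $\eta$ this pushes a given compact subset of $X(T)\setminus N$ into $Y(T)$. Hence $Y(T)\to X(T)\setminus N$ is a weak equivalence. The pair $(X(T),Y(T))$ is thus 3-connected with $\pi_4=\bZ$, and so $X(T)$ is simply-connected with $\pi_2=\bZ$, $\pi_3=0$ and $\pi_4=\bZ$.

On the total space of $X(TP)$ let $\lambda$ be the tautological line bundle of polynomials, let $u=-c_1(\lambda)$, and let $\nu\in H^4$ be the image of the Thom class of $N$. These classes detect $\pi_2$ and $\pi_4$ of the fibre. Write $h\in H^2(P)$ for the hyperplane class. By obstruction theory, the sections pulling $u$ back to $dh$ and $\nu$ back to $\delta h^2$ form a single path component. This is $\Gamma_{d,\delta}$.

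\subsection{Labelled lines}\label{sec:Q}

Let $Q(T)$ be the set of finite subsets of $\bR^\infty\times\Aff(T)$ which inject into $\bR^\infty$. We call their elements \emph{particles}; each consists of a label and a line. Two configurations are close if they are close on the particles whose lines lie in a large compact set. Up to zooming, this is the usual configuration space with labels in the pointed space $Y(T)$. By \cite{Segal}, the collapse map therefore gives a weak equivalence
\begin{equation}\label{eq:Segal}
Q(T)\simeq\Omega^\infty\Sigma^\infty Y(T).
\end{equation}

Call a configuration \emph{bad} if at least three of its particles have lines through the origin, or if two of its particles have the same line through the origin. The other configurations form an open set $Q^\circ(T)$. Let $Q'(T)\subset Q^\circ(T)$ consist of the configurations with at most two particles and no parallel lines. Then
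\begin{equation}\label{eq:QX}
Q^\circ(T)\longleftarrow Q'(T)\lra X(T)
\end{equation}
are weak equivalences. For the first we zoom. For the second, a homotopy inverse labels each line by its image under an embedding $\Aff(T)\to\bR^\infty$.

\subsection{Scanning}\label{sec:scanning}

Give $P$ the Fubini--Study metric, and let $f:C\to P$ be a holomorphic immersion of a compact curve. Choose $\varepsilon>0$ below the injectivity radius, so small that $\exp$ is a local diffeomorphism on the closed $\varepsilon$-disc normal bundle of $f$. A \emph{sheet visible from $y\in P$} is a pair $(p,v)$, where $v$ is normal to $C$ at $p$, $|v|<\varepsilon$ and $\exp(v)=y$. To it we attach the line in $T_yP$ obtained by parallel transport of
$$df(T_pC)-\frac{v}{1-|v|^2/\varepsilon^2}.$$
Given an embedding $e:C\to\bR^\infty$, label this line by $e(p)$. We obtain a section of $Q(TP)$. Its lines through the origin of $T_yP$ are exactly the tangent lines to the branches of $f$ at $y$. In particular it is nowhere bad if and only if $f$ is the normalisation of a nodal curve.

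In that case the section lies in $Q'(TP)$ once $\varepsilon$ is small enough. Choosing such an $\varepsilon$ continuously on $V_{d,g}$ and forgetting the labels defines $\mathscr{S}$.

If the nodal curve has equation $F$, we can refine this. For $y$ off the curve, let $p_y:T_yP\to\cO(d)_y$ be the reduced polynomial whose zero set is the union of the scanned lines, normalised by $p_y(0)=F(y)$. It extends continuously over the curve, because the ratio of a local equation of a branch to its normal coordinate extends continuously and without zeros. At a smooth point of the curve the linear part of $p_y$ is $dF$, and at a node $p_y$ is the quadratic part of $F$. We obtain a $\bC^\times$-equivariant lift
$$\hat{\mathscr{S}}:\hat V_{d,g}\lra\hat\Gamma_{d,\delta}$$
from the space of equations to a space of sections of $\hat X(TP)$, where polynomials now take values in $\cO(d)$. The lift shows that $u$ pulls back to $dh$, and each node contributes $+1$ to $\nu$. So $\mathscr{S}$ does land in $\Gamma_{d,\delta}$. Finally, $\hat\Gamma_{d,\delta}\to\Gamma_{d,\delta}$ is a principal fibration for the group $\mathrm{map}(P,\bC^\times)\simeq\bC^\times$.

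\section{Curves of large degree and proof of Theorem \ref{thm:A} (i)}\label{sec:large}

Throughout this section $k\geq1$ is an integer with
$$3k\leq 2g-3,\qquad d-g\geq 30(k+1).$$
It is enough to show that $\mathscr{S}$ is homologically $k$-connected.

\subsection{Surfaces with tangential structure}

Let $\theta:\bP(TP)\to BSO(2)$ classify $\ell$, and let $\MT$ be the Thom spectrum of $-\ell$. Let $\cM^\theta(\Sigma_{g,r})$ be the moduli space of surfaces of genus $g$ with $r$ boundary components, equipped with a bundle map to $\ell$ which is fixed on the boundary, as in \cite[\S3]{RW}.

\begin{thm}[\cite{RW, RWRes, GMTW}]\label{thm:RW}
The path components of $\cM^\theta(\Sigma_{g,r})$ are indexed by the degree in $H_2(P)$. The maps
$$\cM^\theta(\Sigma_{g,r})\lra\cM^\theta(\Sigma_g)\overset{\alpha}\lra\Omega^\infty\MT,$$
given by gluing on discs and by the Pontrjagin--Thom construction, induce isomorphisms on the homology of corresponding path components in degrees $3*\leq 2g-3$.
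\end{thm}

This is proved in \cite[\S4]{RW} for $\mathrm{Gr}_2^+(TM)\to BSO(2)$, where $M$ is simply-connected of dimension at least five. The proof uses only that the map to $BSO(2)\times M$ is 3-connected, so that all gluing maps are bijective on path components. The map $\bP(TP)\to BSO(2)\times P$ has homotopy fibre $S^3$, so it has this property too. We write $\cM$ for the degree $d$ component of $\cM^\theta(\Sigma_g)$.

\begin{lem}\label{lem:PT}
The space of sections of $Q(TP)$ is weakly equivalent to $\Omega^\infty\MT$, in such a way that scanning a family of immersed curves corresponds to $\alpha$.
\end{lem}

\begin{proof}
By \eqref{eq:Segal} and Atiyah duality for $P$, the space of sections is the infinite loop space of the Thom spectrum of $TP/\ell-TP=-\ell$ over $\bP(TP)$. Under \eqref{eq:Segal}, scanning is the collapse of $P\times\bR^a$ onto a tubular neighbourhood of $(f,e)(C)$. Atiyah duality precomposes this with the collapse for an embedding $P\subset\bR^b$. The composite is the collapse for $C\subset\bR^{a+b}$, which defines $\alpha$.
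\end{proof}

\subsection{Holomorphic immersions}

Put $R=9k+3$. Call a pair $(C,L)$, of a genus $g$ curve and a degree $d$ line bundle, \emph{good} if $C$ has no automorphisms and $H^1(L(-2D))=0$ for every effective divisor $D$ of degree $R$. This is an open condition. It ensures that the 1-jets of sections of $L$ can be prescribed at any $R$ distinct points.

Curves with automorphisms have complex codimension $g-2$. If the second condition fails, then $L=K_C(2D-E)$ with $E$ effective of degree $2g-2-d+2R$, and such bundles have complex codimension at least $d-g+2-3R$. So the pairs which are not good have real codimension greater than $k$.

Let $A$ be the space of holomorphic immersions $f:C\to P$ for which $(C,f^*\cO(1))$ is good. It is open in the bundle with fibres $\bP(H^0(L)^{\oplus 3})$, and so is a connected complex manifold. Let $A^\circ\subset A$ consist of the normalisations of nodal curves. It is an open subset of $V_{d,g}$.

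\begin{lem}\label{lem:special}
The complement of $A^\circ$ in $V_{d,g}$ has real codimension greater than $k$.
\end{lem}

\begin{proof}
Where $H^1(L)=0$ this follows from the count above. For special $L$ we use an argument of Eisenbud and Harris \cite{EH}. Suppose $h^0(L)=e+1$ with $e>d-g$, and let $D$ be a general effective divisor of degree $e-2$. By the trisecant lemma, $L':=L(-D)$ has three sections and maps $C$ birationally to a plane curve of degree $d-e+2$. Irreducible plane curves of degree $d'$ and geometric genus $g$ depend on at most $3d'+g-1$ parameters \cite{Zariski}. So the pairs $(C,L')$ depend on at most $3(d-e+2)+g-9$.

As $h^1(L')=h^1(L)>0$, the divisor $D$ lies in the base locus of $|K_C-L'|$. It is therefore determined by $(C,L')$ up to finitely many choices. Subtracting $e-2$ parameters for $D$ and adding $3e+2$ for the three sections of $L$, we find that the maps $f$ depend on at most $(3d+g-1)-(e-2)$ parameters. Finally $e-2\geq d-g-1>k$.
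\end{proof}

A \emph{type} $\tau$ consists of points $y_1,\ldots,y_r\in P$, not necessarily distinct, and a closed connected complex submanifold $\Omega\subset\prod_i\bP(T_{y_i}P)$. We put $|\tau|:=r+\mathrm{codim}_\bC\,\Omega$. Let $A_\tau$ be the space of $f\in A$ together with distinct points $p_1,\ldots,p_r\in C$, such that $f(p_i)=y_i$ and the tuple of tangent lines lies in $\Omega$.

\begin{prop}\label{prop:marked}
If $r\leq 6k$, then $A_\tau\to\cM\times\Omega$ is homologically $k$-connected.
\end{prop}

\begin{proof}
A triple of sections of $L$ defines an immersion precisely when its 1-jet, a section of $J^1L\otimes\bC^3$, has rank two everywhere. Any jet of rank two at $p$ determines a point of $P$ and an injection of $T_pC$ into the tangent space there. Consider tuples $(C,p_1,\ldots,p_r,L)$ with $(C,L)$ good. Over these, let $\mathcal{J}$ be the bundle of continuous sections of $J^1L\otimes\bC^3$, up to scalars, which have rank two everywhere and satisfy the conditions $\tau$ at the $p_i$.

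We first show that $A_\tau\to\mathcal{J}$ is homologically $k$-connected. By the Mayer--Vietoris spectral sequence it suffices to do so over every sufficiently small open subset of the base. There we may choose a Poincar\'e bundle and a smooth trivialisation of the family of marked curves. We may also work before dividing by the free action of $\bC^\times$.

Apply Proposition \ref{prop:compare} with $M=\Sigma_g$, to the jet map from holomorphic triples to continuous sections. On both sides we impose only that the jets at the $p_i$ have rank two and satisfy $\tau$. A point is bad if the rank there is less than two. If $S$ contains some $p_i$, then $Z_S$ is empty. Otherwise both spaces are bundles with contractible fibres over the space of allowed jets at $S\cup\{p_i\}$, and $Z_S$ is pulled back from there. In either case $h_*(Z_S)=0$.

Matrices of rank less than two have real codimension four. So having $s$ bad points is a condition of codimension $2s$: for continuous sections by transversality, and for holomorphic ones as long as $r+s\leq R$. We need this only for $s\leq 2k+1$, so the proposition applies.

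The bundle $\mathcal{J}$ extends over the orbifold of all tuples $(C,p_i,L)$, and its inclusion in the extended bundle is $k$-connected. The extended bundle is weakly equivalent to the space $\cM_\tau$ of surfaces in $\cM$ with $r$ distinct marked points whose images lie in $\Omega$. This can be checked for each marked curve, as in \cite[\S4]{Au3}. Fix a smooth line bundle of degree $d$. Up to a contractible choice of connection, its rank two sections form a principal $\mathrm{map}(C,\bC^\times)$-bundle over the space of complex bundle maps $TC\to\ell$ of degree $d$. This group is equivalent to $\bC^\times\times H^1(C;\bZ)$. Dividing by scalars, and letting $L$ vary in $\mathrm{Pic}^d(C)\cong H^{0,1}(C)/H^1(C;\bZ)$, takes the homotopy quotient by these two factors. All of this is compatible with evaluation at the $p_i$.

Finally, $\cM_\tau$ fibres over $\Omega$ with fibre a component of $\cM^\theta(\Sigma_{g,r})$, since the bundle map frames each marked point. On fibres, $\cM_\tau\to\cM\times\Omega$ glues on discs. It is thus homologically $k$-connected by Theorem \ref{thm:RW}.
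\end{proof}

\subsection{Removing triple points and tangencies}

Choose $\varepsilon$ and $e$ smoothly over $A$. Scanning gives a map $\varphi:A\to B$, where $B$ is a path component of the space of sections of $Q(TP)$. We shall apply Proposition \ref{prop:compare} with $M=P$, and with bad points as in Section \ref{sec:Q}.

Badness at a given point is a condition of real codimension six on the lines of two or three particles. So having $s$ bad points has codimension $2s$ whenever those lines can be varied independently. In $A$ they can for $s\leq 3k+1$, by the choice of $R$. In $B$ they always can. Indeed, for a family parametrised by a polyhedron $K$, the particles form a space locally homeomorphic to $K\times P$. Their lines define a map on this space which may be perturbed freely, so multi-transversality applies. This verifies hypothesis (ii).

Fix $S\subset P$ with $|S|\leq k$. Call a particle \emph{central} if it lies over a point of $S$ and its line passes through the origin. By the same reasoning,
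\begin{equation}\label{eq:many}
\text{having more than $6k$ central particles has codimension at least $12k+2$}
\end{equation}
in both $A$ and $B$.

Let $\tau$ be a type with all $y_i\in S$. Let $\tilde B$ be the space of sections in $B$ together with distinct chosen particles $\xi_1,\ldots,\xi_r$ over $y_1,\ldots,y_r$. The projection $\tilde B\to B$ is a local homeomorphism. Let $W_\tau\subset\tilde B$ be the closed set where the $\xi_i$ are central with directions in $\Omega$. Let $W_\tau^\circ\subset W_\tau$ be the open subset where there are no other central particles.

\begin{lem}\label{lem:W}
Let $r\leq 6k$. Then $h_j(W_\tau)=0$ for $j\leq k+2|\tau|$, and $h_j(W^\circ_\tau)=0$ for $j\leq\min(k+2|\tau|,\,6k+r)$.
\end{lem}

\begin{proof}
Put $O=\prod_i\Aff(T_{y_i}P)$. We claim that $\tilde B\to B\times O$ is a weak equivalence over every open subset of $O$. Evaluation at $S$ is a fibration, so it is enough to prove the corresponding statement for a single space $Q(T)$. There, removing the chosen particles and recording their lines is a weak equivalence to $Q(T)\times O$, as their labels can be moved to a standard position. Our map then becomes the shear map which adds these lines back. This is a weak equivalence because $Q(T)$ is a connected $H$-space.

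Hence $(\tilde B,\tilde B\setminus W_\tau)\simeq B\times(O,O\setminus\Omega)$. On the other side, $A\times_B\tilde B\to O$ is a submersion along the preimage of $\Omega$, as 1-jets can be prescribed, and this preimage is $A_\tau$. The complex codimension of $\Omega$ in $O$ is $|\tau|$. The Thom isomorphism gives
$$h_j(W_\tau)\cong H_{j-2|\tau|}(B\times\Omega,A_\tau).$$
The first assertion follows from Proposition \ref{prop:marked}, Theorem \ref{thm:RW} and Lemma \ref{lem:PT}.

We prove the second by descending induction on $r$, using the exact sequence
$$h_{j+1}(W_\tau\setminus W_\tau^\circ)\lra h_j(W_\tau^\circ)\lra h_j(W_\tau).$$
Stratify $W_\tau\setminus W_\tau^\circ$ by the number of extra central particles at each point of $S$. By \eqref{eq:many}, the closed part with more than $6k$ central particles contributes nothing in degree $j+1\leq 12k+1$. Any other stratum has $t\geq 1$ extra particles. It is homeomorphic to the quotient of some $W_{\tau'}^\circ$ by a freely acting group which permutes them. Here $\tau'$ has $r+t\leq 6k$ points and $|\tau'|=|\tau|+t$. By (H3), the Cartan--Leray spectral sequence and induction, its group $h_{j+1}$ vanishes.
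\end{proof}

Now stratify $Z_S$ by the number of central particles at each point of $S$. At each point there are either at least three, or exactly two with the same direction. So every stratum with at most $6k$ central particles is a free quotient of some $W_\tau^\circ$ with $|\tau|\geq 3|S|$. Lemma \ref{lem:W} and \eqref{eq:many} give
$$h_j(Z_S)=0\quad\text{for } j\leq\min(k+6|S|,\,6k).$$
This range includes all $j\leq k+5|S|$, which verifies hypothesis (i).

Thus $A^\circ\to B^\circ$ is homologically $k$-connected, and in particular $B^\circ$ is path connected. By \eqref{eq:QX} we have $B^\circ\simeq\Gamma_{d,\delta}$, and shrinking $\varepsilon$ identifies the map with the restriction of $\mathscr{S}$. Together with Lemma \ref{lem:special}, this proves Theorem \ref{thm:A} (i).

\section{Curves with few nodes and proof of Theorem \ref{thm:A} (ii)}\label{sec:few}

Now let $k\geq 1$ be an integer with
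$$2k+2\leq\delta\leq \tfrac{d^2}{400},\qquad d\geq 40(k+1).$$
We show that $\hat{\mathscr{S}}$ is homologically $k$-connected. The same then holds for $\mathscr{S}$, by taking homotopy quotients by $\bC^\times$.

\subsection{The position of the nodes}

Put $e=\lfloor d/4\rfloor$. Let $\mathcal{U}$ be the open set of configurations $\zeta$ of $\delta$ points in $P$ which impose independent conditions on forms of degree $e$.

\begin{lem}\label{lem:jets}
If $\zeta\in\mathcal{U}$ and $|S|\leq 3k+1$, then the 2-jets of forms of degree $d$ can be prescribed on $\zeta\cup S$.
\end{lem}

\begin{proof}
The sheaf $\mathcal{I}_\zeta(e+1)$ is globally generated, by Castelnuovo--Mumford regularity. Multiplying by linear forms, we find for each point of $\zeta\cup S$ a form of degree $e+|S|$ which vanishes at all the other points but not at that one. Cube it and multiply by quadrics. This suffices, as $3(e+|S|)+2\leq d$.
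\end{proof}

\begin{lem}\label{lem:U}
The condition $\zeta\notin\mathcal{U}$ has complex codimension greater than $d/10$, both in the space of all configurations and for the set of nodes of a curve in $V_{d,g}$.
\end{lem}

\begin{proof}
Suppose $\zeta\notin\mathcal{U}$, and let $a$ be the least degree of a curve containing $\zeta$. Then $a(a+1)/2\leq\delta$, so $a<d/14$. The Hilbert function of $\zeta$ has value $a(a+1)/2$ in degree $a-1$, and increases strictly until it reaches $\delta$. So $\zeta$ contains a subset $\zeta_0$ of
$$n_0=\tfrac{a(a+1)}{2}+e-a+1$$
points which imposes independent conditions in degree $e$. For $n_0$ points to lie on a curve of degree $a$ is a condition of codimension at least
$$n_0-\tfrac{a(a+3)}{2}=e-2a+1>\tfrac{d}{10}.$$
This proves the claim for configurations. For $V_{d,g}$ it remains to show that the positions of the nodes $\zeta_0$ define a local submersion.

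We first show that $H^1(\mathcal{I}_\zeta(d-e-1))=0$. We use the following result of Ellia and Peskine \cite[Corollaire 2]{EP}. Let $m$ be maximal with $H^1(\mathcal{I}_\zeta(m))\neq0$, and let $s$ be a positive integer with $s^2\leq\delta$ and $m>s-3+\delta/s$. Then some curve of degree $t$, with $0<t<s$, contains at least $t(m-t+3)$ points of $\zeta$.

If $m\geq d-e-1$, this applies with $s=\lfloor\sqrt\delta\rfloor\leq d/20$, and gives a curve of degree $t<d$ through more than $td/2$ nodes. As our curve is irreducible, this contradicts B\'ezout's theorem. The vanishing follows, and so $\mathcal{I}_\zeta(d-e)$ is globally generated.

The tangent space of $\hat V_{d,g}$ at $F$ is $H^0(\mathcal{I}_\zeta(d))$, and a tangent vector $G$ moves the node $z$ with velocity $-\mathrm{Hess}_z(F)^{-1}dG(z)$. For $z\in\zeta_0$, take a form of degree $e$ which vanishes on $\zeta_0\setminus\{z\}$ but not at $z$, and multiply it by sections of $\mathcal{I}_\zeta(d-e)$. The products move $z$ with arbitrary velocity and fix the rest of $\zeta_0$ to first order.
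\end{proof}

\subsection{Removing the other singular points}

Let $A$ now be the space of pairs $(\zeta,F)$, where $\zeta\in\mathcal{U}$ and $F$ is a form of degree $d$ with a node at each point of $\zeta$. Let $A^\circ$ be the subspace where $F$ has no other singular points. Such an $F$ is irreducible. For otherwise $\zeta$ would contain the intersection of two complementary factors, which by the Cayley--Bacharach theorem fails to impose independent conditions even in degree $d-3$. So $A^\circ$ is open in $\hat V_{d,g}$, and by Lemma \ref{lem:U} the inclusion is $k$-connected.

Let $\mathcal{H}\to P$ be the bundle of non-degenerate quadratic forms $T_yP\to\cO(d)_y$. Its fibres are path connected. By Lemma \ref{lem:jets}, $A$ is an affine bundle over the space of configurations in $\mathcal{U}$ with labels in $\mathcal{H}$.

We use McDuff's theorem \cite{McDuff} in its labelled form \cite[Theorem 4.6 and appendices]{CP}. For a connected manifold $M$ and a bundle $\mathcal{H}$ with path connected fibres, scanning sends labelled configurations of $\delta$ points to compactly supported sections, of degree $\delta$, of the bundle with fibres $S^{T_yM}\wedge(\mathcal{H}_y)_+$. This map is a homology isomorphism in degrees $*\leq\delta/2-1$.

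We need a model of this bundle which contains $\hat X$. Write $\hat X_y$ for the fibre of $\hat X(TP)$, and $J_y\cong\bC^3$ for the space of affine functions $T_yP\to\cO(d)_y$. Set
$$E_y:=\big(\hat X_y\times\{0\}\big)\ \cup\ \big((J_y\setminus 0)\times[0,1]\big)\ \cup\ \big(J_y\times(\tfrac12,1]\big),$$
and call the points of the closed subset $\{0\}\times(\tfrac12,1]$ \emph{bad}. Its complement deformation retracts to $\hat X_y$. The polynomials $q(\,\cdot-x)$ form an open subset $T_yP\times\mathcal{H}_y$ of $E_y$, and zooming shows that the complement of $\{0\}\times\mathcal{H}_y$ in $E_y$ is weakly contractible. Collapsing everything outside $\{|x|<1\}$ therefore gives a weak equivalence
\begin{equation}\label{eq:E}
E_y\lra S^{T_yP}\wedge(\mathcal{H}_y)_+.
\end{equation}
Let $B$ be the space of sections of $E$ of degree $\delta$. Then $B^\circ\simeq\hat\Gamma_{d,\delta}$.

To define $\varphi:A\to B$, choose a small radius $\rho$, continuously on $A$. We ask that the balls of radius $4\rho$ about the points of $\zeta$ be disjoint, and that each meet the curve in two discs crossing only at the centre. Choose $\varepsilon\ll\rho$ continuously, so that the polynomial $p_y$ of Section \ref{sec:scanning} is defined within distance $3\rho$ of $\zeta$, and has degree at most one at distances between $\rho$ and $3\rho$. Regard $j^1_yF$ as an element of $J_y$ using the Chern connection, and put
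$$\varphi(\zeta,F)(y):=\big((1-\mu)\,p_y+\mu\,j^1_yF,\ t\big).$$
Here $t$ and $\mu$ are monotone functions of the distance from $y$ to $\zeta$: $t$ rises from 0 to 1 on $[\rho,2\rho]$, and $\mu$ does so on $[2\rho,3\rho]$.

In the last annulus the affine functions $p_y$ and $j_y^1F$ have the same constant term, and they are equal and non-zero when that term vanishes. So the bad points of $\varphi(\zeta,F)$ are exactly the singular points of $F$ outside $\zeta$. On $A^\circ$ we may shrink $\varepsilon$ until $p_y$ is defined everywhere, and then scale first $\mu$ and then $t$ to zero. This shows that $\varphi:A^\circ\to B^\circ$ is homotopic to $\hat{\mathscr{S}}$.

We apply Proposition \ref{prop:compare} with $M=P$. Badness at a given point has codimension six. Hypothesis (ii) therefore holds in $B$ by transversality, and in $A$ by Lemma \ref{lem:jets}.

For hypothesis (i), let $U\subset B$ be the open set of sections with values in $J_y\times(\tfrac12,1]$ at every $y\in S$. It fibres over $\prod_{y\in S}J_y$, and $Z_S$ is the preimage of zero. The preimage of $Z_S$ in $A$ is
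$$A_S=\{(\zeta,F)\mid \zeta\cap S=\emptyset,\ j^1F|_S=0\},$$
which is cut out transversely. The Thom isomorphism gives
$$h_j(Z_S)\cong H_{j-6|S|}(U,A_S).$$
By Lemmas \ref{lem:jets} and \ref{lem:U}, the map from $A_S$ to the labelled configuration space of $P\setminus S$ is $k$-connected. By \eqref{eq:E}, $U$ is equivalent to the corresponding space of compactly supported sections. For $y$ near a node $z$, the vertex of $p_y$ agrees with $\exp_y^{-1}(z)$ to first order, so under these identifications $\varphi$ is homotopic to McDuff's map. As $k\leq\delta/2-1$, we obtain $h_j(Z_S)=0$ for $j\leq k+6|S|$. This proves Theorem \ref{thm:A} (ii).

\section{Calculations in rational cohomology}\label{sec:calc}

We now prove Theorem \ref{thm:B}. Cohomology has rational coefficients, $d\geq4$, $\delta\geq 0$, and $\mathsf{R}:=H^*(P)=\bQ[h]/(h^3)$.

\subsection{A model for the section space}

\begin{lem}
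The cohomology $\mathsf{H}$ of the total space of $X(TP)$ is the quotient of $\mathsf{R}[u,\nu]$ by the relations
\begin{equation}\label{eq:rel}
u^3-3hu^2+3h^2u-3h\nu,\qquad (u-3h)\nu,\qquad \nu^2-3h^2\nu.
\end{equation}
It is free over $\mathsf{R}$ on $1,u,u^2,\nu$, and $\mathsf{R}\to\mathsf{H}$ is a rational model for the bundle.
\end{lem}

\begin{proof}
The space $N$ is rationally acyclic and its complement is equivalent to $\bC\bP^2$, so the Leray--Hirsch theorem gives the basis. We have $c_1(TP)=3h$ and $c_2(TP)=3h^2$. Along $N$ the normal bundle is $TP$, and the discriminant identifies $\lambda^{2}$ with $(\det TP)^{-2}$. This gives the last two relations.

The 1-jet at the origin is a section of $(\bC\oplus T^*P)\otimes\lambda^{-1}$. It vanishes exactly on $N$, with excess bundle $\lambda^{-1}$. Taking Euler classes gives $u(u^2-3hu+3h^2)=u\nu$, and hence the first relation. The three relations reduce every monomial to the basis, so there are no others.

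Give $h$, $u$ and $\nu$ \emph{weights} 1, 1 and 2. Let $(\mathsf{R}\otimes\Lambda W,D)\to\mathsf{H}$ be the minimal weight-graded Tate resolution, in which a generator of weight $w$ and resolution degree $j$ has degree $2w-j$. As $\mathsf{H}$ is free over $\mathsf{R}$, this reduces modulo $h$ to the minimal model of $\bQ[u,\nu]/(u^3,u\nu,\nu^2)$. So $W$ begins with $u$, $\nu$, and generators $x$, $y$, $z$ of degrees $5$, $5$, $7$ whose differentials are \eqref{eq:rel}. The first syzygies have weight five, so all other generators have degree at least eight.

We map this resolution, over $\mathsf{R}$, to a model of the bundle, one generator at a time. There is no obstruction on the first five generators, and all later obstructions lie in $\mathsf{H}^{\geq 9}=0$. The resulting map is a quasi-isomorphism.
\end{proof}

By Haefliger's theorem \cite{Haefliger, BS}, a Sullivan model of $\Gamma_{d,\delta}$ is obtained as follows. Substitute
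$$u=u_2+dh,\qquad \nu=\nu_4+\nu_2h+\delta h^2,\qquad w=w_n+w_{n-2}h+w_{n-4}h^2$$
for the generators, where $w$ runs over those of degree $n\geq5$. Take the free graded commutative algebra on the subscripted symbols, and read off its differential by comparing coefficients of powers of $h$. For instance,
$$Dx_1=3(d-1)^2u_2-3\nu_2,\qquad Dy_1=\delta u_2+(d-3)\nu_2.$$
The determinant $3\big((d-1)^2(d-3)+\delta\big)$ is non-zero, so $x_1,y_1,u_2,\nu_2$ can be cancelled. What remains has no generators of degree below three, and three generators $x_3,y_3,z_3$ of degree three. Their differentials are multiples of $\nu_4$, and $Dx_3=-3\nu_4$. Hence
\begin{equation}\label{eq:low}
H^1(\Gamma_{d,\delta})=H^2(\Gamma_{d,\delta})=0,\qquad \dim H^3(\Gamma_{d,\delta})=2.
\end{equation}

\subsection{Independence of $d$ and $\delta$}

The bundle $\hat X(TP)$, with values in $\cO(d)$, is modelled by $\mathsf{H}\otimes\Lambda[t]$ with $Dt=u-dh$. Put
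$$a=t\nu,\qquad b=t\big(u^2+(d-3)hu+(d^2-3d+3)h^2\big).$$
By \eqref{eq:rel} we have
$$Da=(3-d)h\nu,\quad Db=3h\nu,\quad \nu a=3h^2a,\quad \nu b=(d^2+3)h^2a,\quad ab=0.$$
So $1,\nu,a,b$ span a differential subalgebra which is free over $\mathsf{R}$. Its inclusion is a quasi-isomorphism, because it is so modulo $h$.

Setting $a'=a/(3-d)$, we find $\nu(b-3a')=-d(d^2-3d+3)h^2a'$. A suitable multiple $b'$ of $b-3a'$ therefore satisfies
$$Da'=h\nu,\quad Db'=0,\quad \nu a'=3h^2a',\quad \nu b'=h^2a',\quad a'b'=0.$$
These formulae do not involve $d$. So the rational homotopy type of $\hat\Gamma_{d,\delta}$ depends only on $\delta$. By \eqref{eq:low} and the Gysin sequence, $H^*(\hat\Gamma_{d,\delta})\cong H^*(\Gamma_{d,\delta})\otimes H^*(S^1)$ additively. The Betti numbers of $\Gamma_{d,\delta}$ are thus independent of $d$.

The model of $\Gamma_{4,\delta}$ is finite-dimensional in each degree, and its differential is polynomial in $\delta$. Its $k$th Betti number therefore takes a single value $\beta_k$ for all but finitely many $\delta$. Together with Theorem \ref{thm:A} and \eqref{eq:low}, this proves all of Theorem \ref{thm:B} except the growth estimate.

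\subsection{Exponential growth}

Let $e_w$ be the number of even generators of $W$ of weight $w$, minus the number of odd ones. Taking Euler characteristics in each weight gives
$$\prod_{w\geq1}(1-s^w)^{-e_w}=1+s+2s^2=:p(s).$$
The model of $\Gamma_{d,\delta}$ inherits a weight grading, in which the coefficient of $h^i$ in a generator of weight $w$ has weight $w-i$. Its weight $w$ part is finite-dimensional and lies in degrees at most $2w$. The Euler characteristic $\chi_w$ of this part therefore satisfies
\begin{equation}\label{eq:chi}
|\chi_w|\leq\sum_{k\leq 2w}\beta_k,
\end{equation}
and these numbers have generating function
$$\chi(s):=\sum_w\chi_ws^w=\prod_{w\geq1}(1-s^w)^{-(e_w+e_{w+1}+e_{w+2})}.$$

The roots of $p$ have modulus $2^{-1/2}$. By M\"obius inversion, $\sum e_ws^w-\log p(s)$ extends holomorphically to $|s|<2^{-1/4}$. Consequently
$$\log\chi(s)-(1+s^{-1}+s^{-2})\log p(s)$$
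extends holomorphically to $0<|s|<2^{-1/4}$. At a root $s_0$ of $p$ we have $1+s_0^{-1}+s_0^{-2}=-1$. Hence $|\chi(s)|\to\infty$ as $s$ approaches $s_0$ radially, and so $\limsup|\chi_w|^{1/w}\geq\sqrt2$. By \eqref{eq:chi} we get $\limsup\beta_k^{1/k}\geq2^{1/4}$, which finishes the proof of Theorem \ref{thm:B}.

\end{document}
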